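\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Reachable states of nonlinear heat equations]{Reachable states of nonlinear heat equations:\\ a characterization by exact linearization}
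\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Laurent and Rosier proved that a one-dimensional heat equation with an analytic nonlinear term $f(x,y,\p_xy)$ can be steered from the boundary between small states that are holomorphic in a sufficiently large disc. We give a necessary and sufficient condition for a state of any size to be the final state of a trajectory with controls in $H^k$, $k\ge2$, or in $C^\infty$. Near zero, the reachable states are exactly the elements of a Bergman--Sobolev space on the square having the space interval as a diagonal. We deduce that the theorem of Laurent and Rosier holds on the optimal domain, and we obtain global exact controllability when $f$ is Lipschitz on the real domain. The proofs rest on a nonlinear transmutation which conjugates the equation to the linear heat equation.
\end{abstract}
\maketitle

\textbf{2020 Mathematics Subject Classification:} 35K58, 93B03, 93B05.

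\textbf{Keywords:} Nonlinear heat equation; exact controllability; reachable states; transmutation; Bergman space; Gevrey class.

\section{Introduction}

Carleman estimates make it possible to steer a semilinear parabolic equation onto a nearby trajectory \cite{FI}. They do not say which functions are values of a trajectory. For the linear heat equation on $[-1,1]$ with two Dirichlet controls, the answer involves the square
\[
D=\{z\in\C;\ |\operatorname{Re}z|+|\operatorname{Im}z|<1\}.
\]
Martin, Rosier and Rouchon \cite{MRR} showed that reachable states are holomorphic in $D$, and that functions holomorphic in a certain disc are reachable. The gap was narrowed in \cite{DE,HKT,Or,KNT} and closed by Hartmann and Orsoni \cite{HO}: with controls in $L^2$, the reachable space is the Bergman space of $D$.

For a nonlinear term $f(x,y,\p_xy)$, Laurent and Rosier \cite{LR} proved exact controllability, with Gevrey controls, between small states holomorphic in a disc of radius $R>\hat R=4e^{1/(2e)}$. They expected the optimal result to hold with $\hat R=1$ and a square in place of the disc. Their method was extended to other equations in \cite{LRR}. Ervedoza, Le Balc'h and Tucsnak \cite{ELT} treated small potentials, nonlocal terms and some semilinear terms by perturbation of the linear theory. For general $f$, the best result known to us is due to Ervedoza and Tendani-Soler \cite{ETS}. With bounded controls, they reach small states that are holomorphic in a rhombus $\{|\operatorname{Re}z|+\alpha|\operatorname{Im}z|<1\}$, $\alpha<1$. This condition is only sufficient, and it excludes the square $D$ itself.

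Here we obtain conditions that are necessary and sufficient, on the square itself, and for states of any size. We consider the system
\begin{align}
\p_ty&=\p_x^2y+f(x,y,\p_xy),&& x\in[-1,1],\ t\in I,\label{eq}\\
y(\pm1,t)&=h_{\pm1}(t),&& t\in I,\label{bc}
\end{align}
where $I=[t_1,t_2]$ with $t_1<t_2$. The function $f$ is real analytic on $[-1,1]\times\cO$, where $\cO\subset\R^2$ is open and convex. We fix a holomorphic extension of $f$ to an open set $\Omega\subset\C^3$ containing $[-1,1]\times\cO$. The set of \emph{states} is
\[
\cU=\{\phi\in C^2([-1,1];\R);\ (\phi(x),\phi'(x))\in\cO\ \ \forall x\in[-1,1]\},
\]
with the $C^2$ topology. A \emph{trajectory} is a solution $y\in C(I;\cU)$ of \eqref{eq}. Its \emph{controls} $h=(h_{-1},h_1)$ are given by \eqref{bc}, and its \emph{final state} is $y(t_2)=y(\cdot,t_2)$.

For $m\in\N$, let $\cA^m$ be the space of the holomorphic functions in $H^m(D)$, and let $\cA^\infty=\bigcap_m\cA^m$. Thus $\cA^0$ is the Bergman space, and $\cA^{m+2}\subset C^m(\overline D)$. We identify a function on $[-1,1]$ with its holomorphic extension when there is one.

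If a state $\phi$ is smooth near $0$, then \eqref{eq} has a unique formal solution $\sum_n\phi_n(x)t^n/n!$ near $x=0$ with $\phi_0=\phi$. Namely $\phi_1=\phi''+f(x,\phi,\phi')$, and so on. As in \cite{LR}, we set $d_n=\phi_n(0)$ and $\tilde d_n=\phi_n'(0)$. Each of these numbers is computed from finitely many derivatives of $\phi$ at $0$. Our main result is the following.

\begin{theorem}\label{thm1}
Let $k\in\{2,3,\dots\}\cup\{\infty\}$ and $\phi\in\cU$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\phi$ is the final state of a trajectory, on some interval $I$, with controls in $H^k(I)$ (in $C^\infty(I)$ if $k=\infty$).
\item[(ii)] $\phi$ is analytic in $(-1,1)$, and
\begin{equation}\label{series}
\sum_{n\ge0}\Big(d_n\frac{z^{2n}}{(2n)!}+\tilde d_n\frac{z^{2n+1}}{(2n+1)!}\Big)
\end{equation}
is the Taylor series at $0$ of a function in $\cA^{2k}$.
\end{enumerate}
Both hold if $\phi\in\cA^{2k}$ and $(z,\phi(z),\phi'(z))\in\Omega$ for all $z\in\overline D$.
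\end{theorem}

Near zero, the condition can be read on the state itself, and the initial state and the time can be prescribed. For this we assume that
\begin{equation}\label{H}
(0,0)\in\cO,\qquad \overline D\times\{(0,0)\}\subset\Omega,\qquad f(z,0,0)=0\quad\forall z\in\overline D.
\end{equation}

\begin{theorem}\label{thm2}
Assume \eqref{H}. Let $T>0$ and let $k\ge2$ be an integer. For a trajectory on $[0,T]$, set $N(y)=\sup_t\|y(t)\|_{C^2}+\|h\|_{H^k(T/2,T)}$. There exist $\eta,C>0$ with the following properties.
\begin{enumerate}
\item[(a)] If $y^0\in C^2([-1,1])$ and $y^1\in\cA^{2k}$ are real on $[-1,1]$ and $\delta:=\|y^0\|_{C^2}+\|y^1\|_{\cA^{2k}}\le\eta$, then there is a trajectory with $y(0)=y^0$, $y(T)=y^1$ and $N(y)\le C\delta$. Its controls are in $H^k(\tau,T)$ for all $\tau\in(0,T)$.
\item[(b)] Conversely, if a trajectory satisfies $N(y)\le\eta$, then $y(T)\in\cA^{2k}$ and $\|y(T)\|_{\cA^{2k}}\le CN(y)$.
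\end{enumerate}
\end{theorem}

The statement expected in \cite{LR} follows. We write $y\in G^{1,2}$ on a compact rectangle if $|\p_x^p\p_t^ny|\le C^{1+p+n}\,p!\,(n!)^2$ there, for some $C$ and all $p,n\in\N$.

\begin{corollary}\label{cor1}
Assume \eqref{H}. Let $T>0$ and let $V\subset\C$ be an open neighborhood of $\overline D$. There is $\eta>0$ such that any two functions $y^0,y^1$ that are holomorphic in $V$, bounded there by $\eta$ and real on $[-1,1]$ are joined by a trajectory $y\in G^{1,2}([-1,1]\times[0,T])$. In particular, the controls are Gevrey of order $2$. If all the numbers $d_n$ of $y^0$ and of $y^1$ vanish, one can also impose $y(0,t)=0$ for all $t$.
\end{corollary}

Taking a disc for $V$, we see that the main theorem of \cite{LR} holds with $\hat R=1$, both for the data and for the radius of convergence of $f$ in $x$. The last assertion gives controllability on $[0,1]$ with one control. Its hypothesis is clearly necessary. It holds by symmetry in the case considered in \cite{LR}, where the data are odd and $f(-x,-y_0,y_1)=-f(x,y_0,y_1)$.

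\begin{corollary}\label{cor2}
Assume that $\cO=\R^2$ and that $\p_{y_0}f$ and $\p_{y_1}f$ are bounded on $[-1,1]\times\R^2$. Let $y^0\in\cU$, $T>0$ and $2\le k\le\infty$. The states reachable from $y^0$ at time $T$, with controls of class $H^k$ near $T$, are exactly those satisfying condition \textup{(ii)} of Theorem \ref{thm1}.
\end{corollary}

Some examples show the role of the assumptions.
\begin{enumerate}
\item For $\p_ty=\p_x^2y+\sin y$, every real $y^1\in\cA^4$, however large, is reachable from every state in any time.
\item For the \emph{viscous Burgers equation} $\p_ty=\p_x^2y-y\p_xy$, the steady state $-2\nu\tanh(\nu x)$ has poles in $D$ if $\nu>\pi/2$, while \eqref{series} reduces to $-2\nu^2z$. So smallness is needed in Theorem \ref{thm2}(b).
\item For the \emph{Allen--Cahn equation} $\p_ty=\p_x^2y+y-y^3$, the function $3/(1-x^2)$ is a supersolution. The constant $4$ is therefore not reachable from $0$, although it is a final state. So smallness is needed in Theorem \ref{thm2}(a).
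\end{enumerate}
We do not treat the rougher controls of \cite{ELT,ETS}, nor the time-dependent and multidimensional equations of \cite{ETS}.

The main step is to conjugate \eqref{eq} to the linear heat equation on the whole of $\cU$. For $f=q(x)y$ this is a classical transmutation \cite{Mar}. Vazquez and Krstic \cite{VK} developed linearizing transformations, in the form of Volterra series, for parabolic equations with Volterra nonlinearities. Ours is obtained from a wave equation, and it gives a meaning on $C^2$ functions to the correspondence between jets studied in \cite{LR}. We borrow two devices from Borel summation: the substitution $t^n/n!\mapsto s^{2n}/(2n)!$ (see \cite{LMS}), and exponential weights for nonlinear convolution equations (see \cite{CT}). Regularity is obtained by introducing parameters, in the spirit of \cite{Ang}.

The transformation is constructed in Section \ref{s2}. In Section \ref{s3} we show that it preserves the relevant function spaces. Section \ref{s4} contains the proofs of the results stated above, and the appendix contains a parabolic regularity lemma.

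\section{Cauchy problems for a nonlinear wave equation}\label{s2}

\subsection{Statement of the linearization result}

\begin{theorem}\label{lin}
There is a real analytic diffeomorphism $\cT$ from $\cU$ onto an open subset of $C^2([-1,1];\R)$, with $(\cT\phi)(0)=\phi(0)$ and $(\cT\phi)'(0)=\phi'(0)$, such that for $y\in C(I;\cU)$ and $u(t)=\cT y(t)$:
\begin{enumerate}
\item[(i)] $y\in C^\infty([-1,1]\times I)$ if and only if $u\in C^\infty([-1,1]\times I)$;
\item[(ii)] $y$ is a trajectory if and only if $\p_tu=\p_x^2u$.
\end{enumerate}
\end{theorem}

To motivate the construction, let $y$ solve \eqref{eq} and set formally $Y=\sum_n\p_t^ny\,s^{2n}/(2n)!$. Then $\p_t$ becomes $\p_s^2$, so that at each fixed time $Y$ solves a wave equation in $(x,s)$, in which the usual product is replaced by a new one. We shall solve this equation in the real square
\[
Q=\{(x,s)\in\R^2;\ |x|+|s|\le1\}.
\]
The map $\cT$ will send the Cauchy data on one diagonal to the Cauchy data on the other.

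\subsection{A Banach algebra}
Our functions take values in a complex Banach algebra $\B$ with a submultiplicative norm $|\cdot|$. It is one of the following: $\C$; $H^m(J)$, with $J$ a compact interval and $m\ge1$; or $\cA^m$, with $2\le m<\infty$. Its elements are continuous functions of a variable $\lambda$, which ranges over a point, $J$ or $\overline D$, and their values are bounded by their norm. Only $\B=\C$ is needed for Theorem \ref{lin}.

Let $d\omega$ be the normalized surface measure on the unit sphere $S^2\subset\R^3$, and let
\[
\kappa(\omega)=\omega_1\omega_2\Big(\frac1{1-\omega_1^2}+\frac1{1-\omega_2^2}\Big).
\]
In the coordinates $\omega=(a,\sqrt{1-a^2}\cos v,\sqrt{1-a^2}\sin v)$ we have $d\omega=da\,dv/(4\pi)$, and we find $\int|\kappa|\,d\omega=4/\pi<2$. For even functions $U,V\in C^1([-r,r];\B)$, define the even function $U\star V$ by $(U\star V)(0)=U(0)V(0)$ and
\begin{equation}\label{star}
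(U\star V)'(s)=U(0)V'(s)+V(0)U'(s)+s\int_{S^2}U'(\omega_1s)V'(\omega_2s)\kappa(\omega)\,d\omega .
\end{equation}

\begin{lemma}\label{lemstar}
The product $\star$ is commutative and associative, has unit $1$, and commutes with the substitutions $s\mapsto bs$, $b\in[-1,1]$. If $U,V$ are of class $C^3$, then $(U\star V)''=U''\star V+U\star V''$.
\end{lemma}

\begin{proof}
Let $\beta_n=(2n)!/n!=4^n\Gamma(n+\frac12)/\sqrt\pi$ and $e_n(s)=s^{2n}/\beta_n$. For $n,l\ge1$,
\[
\int_{S^2}\frac{\omega_1^{2n}\omega_2^{2l}}{1-\omega_1^2}\,d\omega
=\int_0^1a^{2n}(1-a^2)^{l-1}da\int_0^{2\pi}\cos^{2l}v\,\frac{dv}{2\pi}
=\frac1{2l}\,\frac{\beta_n\beta_l}{\beta_{n+l}}.
\]
Hence
\[
(e_n\star e_l)'=\frac{4nl}{\beta_{n+l}}\Big(\frac1{2l}+\frac1{2n}\Big)s^{2n+2l-1}=e_{n+l}'.
\]
Thus $e_n\star e_l=e_{n+l}$, which is also clear if $nl=0$. Moreover $e_n''=ne_{n-1}$ and $e_n(bs)=b^{2n}e_n(s)$. So $t^n\mapsto e_n$ carries the usual product to $\star$ and $\p_t$ to $\p_s^2$, and the lemma holds for even polynomials. These are dense among even $C^j$ functions, and $\star$ is continuous in $C^j$ for each $j\ge1$ by \eqref{star}.
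\end{proof}

Let $E$ be the space of the functions $U\in C(Q;\B)$ that are even in $s$ and satisfy $\p_sU\in C(Q;\B)$. We multiply them by applying $\star$ for each fixed $x$. For $M\ge0$ and $x\in[-1,1]$, set
\[
\|U\|_M=\sup_x|U(x,0)|+2\sup_Qe^{-Ms^2}|\p_sU|,\qquad
[U]_x=|U(x,0)|+2\sup_s|\p_sU(x,s)|.
\]
Both are submultiplicative, since $\omega_1^2+\omega_2^2\le1$ and $\int|\kappa|\,d\omega\le2$. The norms $\|\cdot\|_M$ are complete, mutually equivalent and nonincreasing in $M$. Let $E_0$ be the closed ideal of the functions vanishing on $s=0$. As $\p_sU$ is uniformly continuous and vanishes on $s=0$, we have
\begin{equation}\label{small}
\lim_{M\to\infty}\|U\|_M=0\qquad\forall U\in E_0.
\end{equation}
This is the reason why no smallness assumption will be needed.

Let $\bU\in E^3$ and $\bu=\bU(\cdot,0)$. We call $\bU$ \emph{admissible} if $\bu(x)(\lambda)\in\Omega$ for all $x$ and $\lambda$. This is an open condition. If it holds, pick $\rho>0$ such that the closed polydiscs of radius $2\rho$ centered at these points lie in $\Omega$. Then
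\begin{equation}\label{coef}
c_\alpha:=\frac{\p^\alpha f(\bu)}{\alpha!}\in C([-1,1];\B),\qquad \sup_x|c_\alpha(x)|\le C\rho^{-|\alpha|}\quad\forall\alpha\in\N^3.
\end{equation}
Indeed, by the chain rule and the Sobolev embeddings, the norm of $g(\bu)$ is controlled by the maximum of the derivatives of $g$ of order at most $m$ on the range of $\bu$. Cauchy's inequalities for $g=\p^\alpha f/\alpha!$ then give \eqref{coef}. We define
\[
f_\star(\bU)=\sum_{\alpha\in\N^3}c_\alpha\,(\bU-\bu)^{\star\alpha}.
\]
The series converges in $E$ by \eqref{small}, and its value on $s=0$ is $f(\bu)$.

\begin{lemma}\label{lemcalc}
The map $f_\star$ is holomorphic on the set of admissible triples, and its differential at $\bU$ is $\bV\mapsto\sum_i(\p_if)_\star(\bU)\star V_i$. If $\bU$ is smooth on $Q$, then
\begin{equation}\label{chain}
\p_s^2f_\star(\bU)=\sum_i(\p_if)_\star(\bU)\star\p_s^2U_i .
\end{equation}
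\end{lemma}

\begin{proof}
Fix $\bU$. For $M$ large, $\bU$ belongs to the open set of the $\bV$ with $\max_i\|V_i-u_i\|_M<\rho$. For such a $\bV$, with trace $\bv$ on $s=0$, we have $\|V_i-u_i\|_M=\|v_i-u_i\|_M+\|V_i-v_i\|_M$. We may therefore expand $\sum c_\alpha(\bV-\bu)^{\star\alpha}$ in powers of $\bv-\bu$ and $\bV-\bv$ and rearrange the terms, which gives $f_\star(\bV)$. Thus $f_\star$ is locally a normally convergent power series, and the first assertion follows. For \eqref{chain}, we apply $\p_s^2$ term by term, using Lemma \ref{lemstar}. The resulting series converges in $E$.
\end{proof}

\subsection{The linear Cauchy problems}
Let $X$ be the space of the functions in $C^2(Q;\B)$ that are even in $s$. If $Y\in X$, then $Y$ and $\p_xY$ belong to $E$. Write $\Box=\p_s^2-\p_x^2$ and $C^2_\B=C^2([-1,1];\B)$. Define $\gamma_0,\gamma_1:X\to C^2_\B$ by
\[
\gamma_0Y(x)=Y(x,0),\qquad \gamma_1Y(x)=Y(0,x)+\int_0^x(\p_xY)(0,s)\,ds .
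\]
Knowing $\gamma_0Y$ amounts to knowing the Cauchy data of $Y$ on $s=0$. Knowing the even and odd parts of $\gamma_1Y$ amounts to knowing those on $x=0$. The function $W\phi=\frac12(\phi(x+s)+\phi(x-s))$ satisfies $\Box W\phi=0$ and $\gamma_0W\phi=\gamma_1W\phi=\phi$.

For $F\in E$, let $K_0F$ and $K_1F$ be the d'Alembert solutions of $\Box Y=F$ with zero Cauchy data on $s=0$ and on $x=0$, respectively. They are even in $s$, and
\begin{align}
(\p_s\pm\p_x)K_0F(x,s)&=\int_0^sF(x\pm\tau,s-\tau)\,d\tau,\label{K0}\\
(\p_x\pm\p_s)K_1F(x,s)&=-\int_0^xF(x-\tau,s\pm\tau)\,d\tau.\label{K1}
\end{align}
Each right-hand side has a continuous derivative in $s$, and a continuous derivative along the line of integration. Hence $K_j:E\to X$ is bounded. By uniqueness for the wave equation, for $Y\in X$ and $j=0,1$,
\begin{equation}\label{duh}
\Box Y=F,\quad\gamma_jY=\phi\qquad\Longleftrightarrow\qquad Y=W\phi+K_jF.
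\end{equation}

The functions $K_0F$ and $\p_xK_0F$ lie in $E_0$. If $F\in E_0$, then $|F|$ and $|\p_sF|$ are at most $\frac12e^{Ms^2}\|F\|_M$, and no boundary term appears when \eqref{K0} is differentiated in $s$. Since $e^{-Ms^2}\int_0^{|s|}e^{M\tau^2}d\tau\le M^{-1/2}$, we obtain
\begin{equation}\label{est0}
\|K_0F\|_M+\|\p_xK_0F\|_M\le2M^{-1/2}\|F\|_M\qquad\forall F\in E_0 .
\end{equation}
From \eqref{K1} and its derivative in $s$, we obtain
\begin{equation}\label{est1}
[K_1F]_x+[\p_xK_1F]_x\le C\Big|\int_0^x[F]_\xi\,d\xi\Big|\qquad\forall F\in E.
\end{equation}

\begin{lemma}\label{lemlin}
Let $A,B\in E$ and $\cL Z=A\star Z+B\star\p_xZ$. For $j=0,1$, the operator $\mathrm{Id}-K_j\cL$ is an automorphism of $X$, and $\gamma_j$ is an isomorphism from $\{Z\in X;\ \Box Z=\cL Z\}$ onto $C^2_\B$.
\end{lemma}

\begin{proof}
The operator $\cL K_0$ maps $E$ into $E_0$, and by \eqref{est0} it is a strict contraction of $E_0$ for $M$ large. By \eqref{est1}, $[(\cL K_1)^nF]_x\le C^n|x|^n\|F\|_0/n!$. In both cases the Neumann series converges, so $\mathrm{Id}-\cL K_j$ is invertible on $E$. Then $\mathrm{Id}+K_j(\mathrm{Id}-\cL K_j)^{-1}\cL$ is the inverse of $\mathrm{Id}-K_j\cL$. The second assertion follows from \eqref{duh}.
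\end{proof}

\subsection{The nonlinear Cauchy problem}
We introduce a parameter $\theta=(a,b,c)\in\B^3$ and set
\[
\cF_\theta(Y)=b\,f_\star(a+bx,\ c+bY,\ \p_xY).
\]
Equation \eqref{eq} corresponds to $\theta_0=(0,1,0)$. A pair $(\theta,\phi)\in\B^3\times C^2_\B$ is called admissible if the triple $\bu=(a+bx,c+b\phi,\phi')$ is.

\begin{proposition}\label{wave}
For each admissible pair, the problem
\begin{equation}\label{NLW}
\Box Y=\cF_\theta(Y),\qquad\gamma_0Y=\phi
\end{equation}
has a unique solution $Y=\cY(\theta,\phi)\in X$. Set $\cT_\theta\phi=\gamma_1Y$. Then:
\begin{enumerate}
\item[(i)] $\cY$ is holomorphic, and $\Psi(\theta,\phi)=(\theta,\cT_\theta\phi)$ is a local biholomorphism;
\item[(ii)] if $\{\theta\}\times[\phi,\tilde\phi]$ consists of admissible pairs and $\cT_\theta\phi=\cT_\theta\tilde\phi$, then $\phi=\tilde\phi$;
\item[(iii)] $\cY$ and $\Psi$ commute with evaluation at any point $\lambda$.
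\end{enumerate}
\end{proposition}

\begin{proof}
Let $F^0=bf(\bu)$ and $Y^0=W\phi+K_0F^0$. By \eqref{duh}, the solutions of \eqref{NLW} are the functions $Y^0+K_0R$, where $R\in E_0$ is a fixed point of
\[
R\longmapsto\cF_\theta(Y^0+K_0R)-F^0=b\sum_{\alpha\ne0}c_\alpha\bV(R)^{\star\alpha}.
\]
Here $\bV(R)=(0,bZ,\p_xZ)\in E_0^3$, with $Z=Y^0-\phi+K_0R$. By \eqref{coef}, the series is a Lipschitz function of $\bV$ on $\{\max_i\|V_i\|_M\le\rho/2\}$, with a constant independent of $M$, and it vanishes at $0$. By \eqref{small} and \eqref{est0}, $\|\bV(0)\|_M\to0$ and $R\mapsto\bV(R)$ has Lipschitz constant $O(M^{-1/2})$. For all large $M$, our map is thus a strict contraction of the closed unit ball of $(E_0,\|\cdot\|_M)$. This gives existence. Any two fixed points lie in this ball for $M$ large, which gives uniqueness, and (iii) follows.

By Lemma \ref{lemcalc}, the differential of $\cF_\theta$ at $Y$ is an operator $\cL$ as in Lemma \ref{lemlin}. The implicit function theorem, applied to $Y-W\phi-K_0\cF_\theta(Y)=0$, shows that $\cY$ is holomorphic. The differential of $\cT_\theta$ is the map $\gamma_0Z\mapsto\gamma_1Z$, where $\Box Z=\cL Z$. It is invertible by Lemma \ref{lemlin}, which proves (i).

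In (ii), the difference $Z$ of the two solutions satisfies $\gamma_1Z=0$ and $\Box Z=\cL Z$, where $\cL$ is the average of $d\cF_\theta$ over the segment joining them. Hence $Z=0$.
\end{proof}

\subsection{Application to the semilinear heat equation}
Take $\B=\C$ and $\cT=\cT_{\theta_0}$. Let $\phi\in\cU$, $Y=\cY(\theta_0,\phi)$ and $\psi=\cT\phi$. The definition of $\gamma_1$ gives $\psi(0)=\phi(0)$ and $\psi'(0)=\phi'(0)$. For $(a,b)\in Q$, set
\[
S_{a,b}\phi(x)=\int_0^x\phi'(a+b\xi)\,d\xi,\qquad S_b=S_{0,b},
\]
so that $\phi(a+bx)=\phi(a)+bS_{a,b}\phi(x)$. The substitution $(x,s)\mapsto(a+bx,bs)$ maps $Q$ into $Q$ and commutes with $\star$, hence with $f_\star$. For $b\ne0$, the function $b^{-1}(Y(a+bx,bs)-\phi(a))$ is therefore the solution of \eqref{NLW} with parameter $(a,b,\phi(a))$ and datum $S_{a,b}\phi$. Evaluating it at $(0,1)$, or applying $\gamma_1$ when $a=0$, we get
\begin{gather}
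Y(a,b)=\phi(a)+b\,\cY\big((a,b,\phi(a)),S_{a,b}\phi\big)(0,1),\label{sc1}\\
\cT_{(0,b,\phi(0))}S_b\phi=S_b\psi.\label{sc2}
\end{gather}
Both identities also hold for $b=0$, when $\cT_\theta$ is the identity.

The whole construction can be carried out on $[-r,r]$ and $rQ$ for $r<1$. By uniqueness, it then yields the restrictions of $Y$ and $\psi$. We refer to this fact as \emph{locality}.

\begin{proof}[Proof of Theorem \ref{lin}]
The fixed point iteration preserves real functions, and $\cU$ is convex. By Proposition \ref{wave}, $\cT$ is thus an injective local analytic diffeomorphism from $\cU$ into $C^2([-1,1];\R)$.

(i) Consider the continuous maps from $[-1,1]\times I$ to $\C^3\times C^2_\C$ given by
\begin{equation}\label{pq}
p(b,t)=\big((0,b,y(0,t)),S_by(t)\big),\qquad q(b,t)=\big((0,b,u(0,t)),S_bu(t)\big).
\end{equation}
By \eqref{sc2}, $\Psi\circ p=q$, so $p$ is smooth if and only if $q$ is. Since $y(b,t)=y(0,t)+b\,(S_by(t))(1)$, the map $p$ is smooth if and only if $y$ is. The same holds for $q$ and $u$.

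(ii) Suppose first that $y$ and $u$ are smooth, and let $Y(t)=\cY(\theta_0,y(t))$. By \eqref{sc1}, $Y$ is smooth on $Q\times I$. Apply $\p_t$ and $\p_s^2$ to \eqref{NLW}. By Lemma \ref{lemcalc}, both $\p_tY$ and $\p_s^2Y$ solve $\Box Z=\cL Z$, where $\cL=d\cF_{\theta_0}(Y(t))$. So does $Z=\p_tY-\p_s^2Y$. Equation \eqref{NLW} on $s=0$ and the identity $\p_x\p_sY(0,0)=0$ give
\[
\gamma_0Z=\p_ty-\p_x^2y-f(x,y,\p_xy),\qquad\gamma_1Z=\p_tu-\p_x^2u .
\]
By Lemma \ref{lemlin}, each of these vanishes if and only if
\begin{equation}\label{Yt}
\p_tY=\p_s^2Y.
\end{equation}
In general, a solution of either equation is smooth in the open rectangle, by interior parabolic regularity. By locality, (i) and the smooth case, the other equation holds in the open rectangle. It extends to the closed one by continuity.
\end{proof}

\section{Correspondence between the nonlinear and the linear states}\label{s3}

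Throughout this section $y\in C(I;\cU)$ and $u(t)=\cT y(t)$.

\begin{proposition}\label{an}
\begin{enumerate}
\item[(i)] A state $\phi$ is analytic in $(-1,1)$ if and only if $\cT\phi$ is. In that case \eqref{series} is the Taylor series of $\cT\phi$ at $0$.
\item[(ii)] A trajectory on $[t_1,t_2]$ is in $G^{1,2}([-r,r]\times[\tau,t_2])$ for all $r<1$ and $\tau>t_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r<1$. Say that a function on $[-r,r]\times I$ is \emph{uniformly analytic} if it has a continuous extension to $V\times I$, holomorphic in $x$, for some convex complex neighborhood $V$ of $[-r,r]$. If $u$ is uniformly analytic, so is the map $q$ in \eqref{pq}. Composing $q$ with local inverses of $\Psi$, we extend $p$ near each point of $[-r,r]\times I$. These extensions agree by the identity theorem, so $p$ and $y$ are uniformly analytic by compactness. The converse is proved in the same way. For functions independent of $t$, this is the first part of (i).

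Next, work on $[-r,r]$, where $\psi=\cT\phi$ is smooth. Let $u$ be the heat flow on $\R$ of a $C_c^\infty$ extension of $\psi|_{[-r,r]}$. For small $t\ge0$, $y=\cT^{-1}u$ is a smooth trajectory starting from $\phi$, with the same Cauchy data as $u$ on $x=0$. Hence $\psi^{(2n)}(0)=\p_t^nu(0,0)=\p_t^ny(0,0)=d_n$, and likewise $\psi^{(2n+1)}(0)=\tilde d_n$.

In (ii), $u$ solves the heat equation. As is classical, it is then uniformly analytic on $[-r',r']\times[\tau,t_2]$ for $r<r'<1$. Hence so is $y$. By \eqref{sc1} and compactness, $Y(t)$ extends holomorphically to a fixed complex neighborhood of $[-r,r]\times\{0\}$, with a bound independent of $t\in[\tau,t_2]$. By \eqref{Yt}, $\p_x^j\p_t^ny=\p_x^j\p_s^{2n}Y|_{s=0}$. Cauchy's inequalities bound this by $C^{1+j+n}j!\,(2n)!$, and $(2n)!\le4^n(n!)^2$.
\end{proof}

For an integer $k\ge2$, let
\[
\cZ^k(I)=C^2([-1,1];H^{k-1}(I))\subset C(I;C^2([-1,1])).
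\]
By \eqref{eq}, a trajectory in $\cZ^k(I)$ has controls in $H^k(I)$. Lemma \ref{reg} in the appendix gives the converse away from the initial time.

\begin{proposition}\label{time}
We have $y\in\cZ^k(I)$ if and only if $u\in\cZ^k(I)$. Under \eqref{H}, if either norm is small enough, then it bounds the other up to a constant.
\end{proposition}

\begin{proof}
If $y\in\cZ^k(I)$, apply Proposition \ref{wave} with $\B=H^{k-1}(I)$ and $\theta=\theta_0$. By part (iii), the transform of $y$ is $u$.

Conversely, let $u\in\cZ^k(I)$ and $t_0\in I$. Take a closed interval $J$ of length $\varepsilon$ which is a neighborhood of $t_0$ in $I$. Parametrize it affinely by $[0,1]$, and let $\B=H^{k-1}([0,1])$. After this change of variable, $\|u-u(t_0)\|_{C^2_\B}=O(\sqrt\varepsilon)$. The $\B$-valued map $\cT$ is invertible near the constant function $y(t_0)$. For small $\varepsilon$, there is thus $\tilde y\in C^2_\B$, within $O(\sqrt\varepsilon)$ of $y(t_0)$, such that $\cT\tilde y(t)=u(t)$ on $J$. Local injectivity of the scalar map $\cT$ gives $\tilde y=y$ on $J$. Finitely many such intervals cover $I$, so $y\in\cZ^k(I)$.

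Under \eqref{H} we have $\cT0=0$. The estimates follow from the Lipschitz continuity near $0$ of the $H^{k-1}(I)$-valued map $\cT$ and of its local inverse.
\end{proof}

\begin{proposition}\label{berg}
Let $m\ge4$ be an integer, $\phi\in\cU$ and $\psi=\cT\phi$.
\begin{enumerate}
\item[(i)] If $\phi\in\cA^m$ and $(z,\phi(z),\phi'(z))\in\Omega$ for all $z\in\overline D$, then $\psi\in\cA^m$.
\item[(ii)] Under \eqref{H}, if one of $\phi,\psi$ lies in $\cA^m$ and has small enough norm, then the other lies in $\cA^m$, and the two norms are comparable.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\B=\cA^{m-2}$, and let $\iota\in\B$ be the function $\lambda\mapsto\lambda$. For $g\in\B$, the map $\xi\mapsto g(\xi\,\cdot)$ from $[-1,1]$ to $\B$ is continuous and bounded by $C|g|$. For $|\xi|\ge1/2$ this follows from the continuity of dilations in $L^2$, and for $|\xi|\le1/2$ from Cauchy's inequalities. Therefore
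\[
\Sigma\phi(x)(\lambda):=S_\lambda\phi(x)=\phi'(0)x+\int_0^x(x-\xi)\,\lambda\phi''(\lambda\xi)\,d\xi
\]
defines a bounded operator $\Sigma:\cA^m\to C^2_\B$.

In the other direction, suppose that $g\in C^2([-1,1])$ and $\Phi\in C^2_\B$ satisfy $\Phi(x)(\lambda)=S_\lambda g(x)$ for real $\lambda$. Then $\Phi'(0)=g'(0)$ and $\Phi''(1)(\lambda)=\lambda g''(\lambda)$. Division by $\lambda$ is bounded on the functions of $\B$ that vanish at $0$, and integration is bounded from $\cA^j$ to $\cA^{j+1}$. Hence
\begin{equation}\label{back}
g\in\cA^m,\qquad\|g\|_{\cA^m}\le C\big(|g(0)|+\|\Phi\|_{C^2_\B}\big).
\end{equation}

Let $\theta=(0,\iota,\phi(0))$. In (i), the pair $(\theta,\Sigma\phi)$ is admissible, since the corresponding triple is $(\lambda x,\phi(\lambda x),\phi'(\lambda x))$. By Proposition \ref{wave}(iii) and \eqref{sc2}, the function $\Phi=\cT_\theta\Sigma\phi$ equals $S_\lambda\psi$ for real $\lambda$. So \eqref{back} applies to $g=\psi$.

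Under \eqref{H}, the pair $((0,\iota,0),0)$ is admissible and fixed by $\Psi$, and $\Psi$ is bi-Lipschitz near it. If $\phi$ is small in $\cA^m$, the preceding argument thus gives $\|\psi\|_{\cA^m}\le C\|\phi\|_{\cA^m}$. If $\psi$ is small in $\cA^m$, then, as $\phi(0)=\psi(0)$, there is $\Phi\in C^2_\B$ with $\cT_\theta\Phi=\Sigma\psi$ and $\|\Phi\|_{C^2_\B}\le C\|\psi\|_{\cA^m}$. Moreover $\phi=\cT^{-1}\psi$ is small in $C^2([-1,1])$. For real $\lambda$, the functions $\Phi(\cdot)(\lambda)$ and $S_\lambda\phi$ are then uniformly small in $C^2$, and they have the same image under $\cT_{(0,\lambda,\phi(0))}$ by \eqref{sc2}. They coincide by Proposition \ref{wave}(ii), and \eqref{back} applies to $g=\phi$.
\end{proof}

\section{Proofs of the main results}\label{s4}

We use the following theorem of Hartmann and Orsoni \cite{HO}. For the linear heat equation on $(-1,1)\times(0,T)$ with zero initial state, the map from the Dirichlet data in $L^2(0,T)^2$ to the state at time $T$ has range $\cA^0$. By the closed graph and open mapping theorems, this map is bounded into $\cA^0$ and has a bounded right inverse. We need a version for smoother controls; see \cite{KNT} for related statements.

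\begin{lemma}\label{heat}
Let $k\ge2$ be an integer and $I=[0,T]$.
\begin{enumerate}
\item[(i)] If $u\in\cZ^k(I)$ solves the heat equation, then $u(T)\in\cA^{2k}$ and $\|u(T)\|_{\cA^{2k}}\le C\|u\|_{\cZ^k(I)}$.
\item[(ii)] For each real $\psi\in\cA^{2k}$, the heat equation has a real solution with $u(0)=0$, $u(T)=\psi$ and $\|u\|_{\cZ^k(I)}\le C\|\psi\|_{\cA^{2k}}$.
\item[(iii)] For each real $\psi\in\cA^\infty$, it has a real solution $u\in C^\infty([-1,1]\times I)$ with $u(T)=\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $h\in H^k(I)^2$ be the boundary values of $u$. Pick a smooth $\chi$ equal to $0$ near $0$ and to $1$ on $[T/2,T]$. Let $u_1$ be the solution with zero initial state and boundary values $\chi h$. Then $\p_x^{2k}u_1=\p_t^ku_1$ is the solution with zero initial state and boundary values $(\chi h)^{(k)}\in L^2$. Hence $\p_x^{2k}u_1(T)\in\cA^0$, and $u_1(T)\in\cA^{2k}$. The difference $u-u_1$ has zero boundary values on $[T/2,T]$, so its sine series at time $T$ has coefficients with Gaussian decay and defines an entire function. All these operations are bounded.

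(ii) Reach $\psi^{(2k)}$ from zero with real controls in $L^2$, and integrate the solution $k$ times from $t=0$. We obtain a solution $u_1$ with $\p_x^{2k}u_1(T)=\psi^{(2k)}$, whose controls, extended by zero for $t<0$, are in $H^k$. By \eqref{four} below and the equation, $\|u_1\|_{\cZ^k(I)}\le C\|\psi\|_{\cA^{2k}}$. The remainder $\psi-u_1(T)$ is a polynomial of degree less than $2k$. Every polynomial is reached from zero by a solution smooth on $[-1,1]\times I$ (see \cite{MRR}, or the main theorem of \cite{LR} with $f=0$). As the remainder lies in a fixed finite-dimensional space, the estimate is preserved.

(iii) We use the rotation $z\mapsto iz$ as in \cite{SW}, and the contour of \cite{ETS}. Let $g\in C_c^\infty(\R)$ be equal to $\psi(i\xi)$ for $\xi\in[-1,1]$, and set
\[
v(z,t)=(4\pi t)^{-1/2}\int_\R e^{-(z-\xi)^2/(4t)}g(\xi)\,d\xi .
\]
For $z\in\overline D$, replace the part $[-1,1]$ of the path by $[-1,z]\cup[z,1]$. On the whole new path $\operatorname{Re}(z-\xi)^2\ge0$, so $|v|\le Ct^{-1/2}$ on $\overline D$. The same argument, applied to $g^{(j+2n)}$, gives $|\p_z^j\p_t^nv|\le C_{j,n}t^{-1/2}$. These bounds are integrable in $t$, so all the derivatives of $v$ extend continuously to $\overline D\times[0,T]$. By the identity theorem, $v(z,0)=\psi(iz)$. We take $u(x,t)=\operatorname{Re}v(-ix,T-t)$.
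\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{an}(i), condition (ii) means that $\psi=\cT\phi$ belongs to $\cA^{2k}$.

Assume (i) with $k$ finite. By Lemma \ref{reg}, the trajectory $y$ is in $\cZ^k$ near its final time. So is $u=\cT y$ by Proposition \ref{time}, and $u$ solves the heat equation by Theorem \ref{lin}. Lemma \ref{heat}(i) gives $\psi\in\cA^{2k}$. If the controls are smooth, this applies to every finite $k$.

Conversely, let $\psi\in\cA^{2k}$, and let $u$ be given by Lemma \ref{heat}(ii) or (iii). The set $\cT(\cU)$ is open and contains $u(T)$. Hence $y=\cT^{-1}u$ is defined on some interval $[T-\varepsilon,T]$, and it is a trajectory with final state $\phi$. It belongs to $\cZ^k$ by Proposition \ref{time} if $k$ is finite, and it is smooth by Theorem \ref{lin}(i) if $k=\infty$. This proves (i).

The last assertion follows from Proposition \ref{berg}(i).
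\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(a) Let $\psi^j=\cT y^j$. Since $\cT0=0$, Theorem \ref{lin} and Proposition \ref{berg}(ii) give $\|\psi^0\|_{C^2}+\|\psi^1\|_{\cA^{2k}}\le C\delta$. Extend $\psi^0$ to a function in $C^2_c(-2,2)$ of norm $O(\delta)$, and let $v$ be its heat flow on $\R$. Then $v$ is $O(\delta)$ in $C([0,T];C^2)$ and in $\cZ^k([\tau,T])$ for each $\tau>0$, and $\|v(T)\|_{\cA^{2k}}\le C\delta$. Add to $v$ the solution given by Lemma \ref{heat}(ii) for the target $\psi^1-v(T)$. The sum $u$ joins $\psi^0$ to $\psi^1$ and obeys the same bounds. If $\eta$ is small, $u$ stays in $\cT(\cU)$. By Theorem \ref{lin} and Proposition \ref{time}, $y=\cT^{-1}u$ has the required properties.

(b) Let $J=[3T/4,T]$. Lemma \ref{reg} gives $\|y\|_{\cZ^k(J)}\le CN(y)$. By Proposition \ref{time} and Lemma \ref{heat}(i), $\|\cT y(T)\|_{\cA^{2k}}\le CN(y)$. We conclude with Proposition \ref{berg}(ii).
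\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Pick $L>1$ such that $L\overline D\subset V$ and $L\overline D\times\{(0,0)\}\subset\Omega$. The change of unknown $y(Lx,L^2t)$ replaces $f$ by $L^2f(Lx,y_0,y_1/L)$. By analytic continuation, this function satisfies our assumptions, including \eqref{H}, once $\cO$ is replaced by a small disc. So Theorem \ref{thm2}(a) applies on $[-L,L]$, with $k=2$. The data are small in $H^4(LD)$ by Cauchy's inequalities.

We steer $0$ to $y^0$ during $[-T,0]$, and $y^0$ to $y^1$ during $[0,T]$. The two pieces form a trajectory on $[-L,L]\times[-T,T]$. By Proposition \ref{an}(ii), it belongs to $G^{1,2}([-1,1]\times[0,T])$.

If all the $d_n$ vanish, then $\psi^0$ and $\psi^1$ are odd by Proposition \ref{an}(i). In the proof of Theorem \ref{thm2}(a), we may then replace $u$ by its odd part. This gives $y(0,t)=u(0,t)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
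Necessity is contained in Theorem \ref{thm1}. Conversely, if $y^1$ satisfies (ii), it is the final state of a trajectory $\bar y\in\cZ^2([t_0,T])$ with controls in $H^k$, where $t_0=T-2\varepsilon>0$. In particular $\bar y$ and $\p_x\bar y$ are H\"older continuous. It remains to steer $y^0$ onto $\bar y$, which is done by a standard argument \cite{FI,DFGZ}.

Extend $f$, $\bar y$ and $\bar p=\p_x\bar y$ to $|x|\le2$ by their values at $x=\pm1$. Extend $y^0$ to a function in $C_c^2(-2,2)$, and solve \eqref{eq} on $(-2,2)\times(0,t_0)$ with zero boundary values. This is possible since $f$ is globally Lipschitz in $(y_0,y_1)$. Let $w^0\in C^2_c(-2,2)$ be equal to $y(t_0)-\bar y(t_0)$ on $[-1,1]$. Write
\[
f(x,\bar y+\zeta,\bar p+\p_x\zeta)-f(x,\bar y,\bar p)=a_\zeta\,\zeta+b_\zeta\,\p_x\zeta,
\]
where $a_\zeta$ and $b_\zeta$ are the averages of $\p_{y_0}f$ and $\p_{y_1}f$ along the segment. They are bounded independently of $\zeta\in L^2(t_0,t_0+\varepsilon;H_0^1(-2,2))$. By \cite{DFGZ}, the linear system
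\[
\p_tw=\p_x^2w+a_\zeta w+b_\zeta\p_xw+\mathbf 1_{(3/2,2)}v,\qquad w(\pm2,t)=0,\qquad w(t_0)=w^0
\]
can be driven to $w(t_0+\varepsilon)=0$ with $\|v\|_{L^2}\le C\|w^0\|_{L^2}$. Here $C$ depends only on $\varepsilon$ and on the $L^\infty$ bounds of the coefficients.

Associate with $\zeta$ the set of all such solutions $w$. These sets are nonempty and convex. They lie in a fixed bounded subset of $L^2(H^2)\cap H^1(L^2)$, which is relatively compact in $L^2(H^1_0)$, and the graph of the correspondence is closed. Kakutani's theorem gives a fixed point $w$. Interior $L^p$ and Schauder estimates show that $y$ on $[0,t_0]$ and $w$ on $[t_0,t_0+\varepsilon]$ are continuous with values in $C^2([-1,1])$. We continue $y$ by $\bar y+w$ on $[t_0,t_0+\varepsilon]$, and by $\bar y$ afterwards.
\end{proof}

\appendix
\section{Time regularity of the trajectories}

\begin{lemma}\label{reg}
Let $k\ge2$ be an integer, and let $y$ be a trajectory on $I=[t_1,t_2]$ with controls in $H^k(I)$. Then $y\in\cZ^k([\tau,t_2])$ for all $\tau\in(t_1,t_2)$. If \eqref{H} holds and $N=\sup_t\|y(t)\|_{C^2}+\|h\|_{H^k(I)}$ is small enough, then $\|y\|_{\cZ^k([\tau,t_2])}\le C_\tau N$.
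\end{lemma}

\begin{proof}
Let $w$ solve $\p_tw-\p_x^2w=g$ and $w(\pm1,\cdot)=\ell_\pm$ for $t\in\R$, where the data have compact support and $w$ vanishes in the past. Take the Fourier transform in $t$, with dual variable $\nu$, and let $\mu=\sqrt{i\nu}$ and $\langle\mu\rangle=1+|\mu|$. Then
\begin{gather*}
\hat w(x)=\sum_\pm\frac{\sinh\mu(1\pm x)}{\sinh2\mu}\,\hat\ell_\pm+\int_{-1}^1G(x,\xi)\hat g(\xi)\,d\xi,\\
G(x,\xi)=\frac{\sinh\mu(1+\min(x,\xi))\,\sinh\mu(1-\max(x,\xi))}{\mu\sinh2\mu}.
\end{gather*}
For $j=0,1$ we have $|\p_x^jG|\le C\langle\mu\rangle^{j-1}e^{-|\mu||x-\xi|/\sqrt2}$. By the Cauchy--Schwarz inequality,
\[
|\hat w(x)|+\langle\mu\rangle^{-1}|\p_x\hat w(x)|\le C\big(|\hat\ell|+\langle\mu\rangle^{-3/2}\|\hat g\|_{L^2_x}\big).
\]
Plancherel's theorem and dominated convergence yield
\begin{equation}\label{four}
\|w\|_{C_xH_t^\sigma}+\|\p_xw\|_{C_xH_t^{\sigma-1/2}}\le C\big(\|\ell\|_{H^\sigma}+\|g\|_{L^2_xH_t^{\sigma-3/4}}\big).
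\end{equation}
The same estimate holds on $(-\infty,t_2]$, since extending the data beyond $t_2$ does not change $w$ before $t_2$.

Let $P(\sigma)$ be the assertion that $y\in C_xH_t^\sigma$ and $\p_xy\in C_xH_t^{\sigma-1/2}$ on $[\tau,t_2]$, for every $\tau>t_1$. Since $y$, $\p_ty$ and $\p_xy$ are continuous, $P(1/2)$ holds. Assume $P(\sigma)$, with $1/2\le\sigma\le k-1/4$. The range of $(y,\p_xy)$ is compact in $\cO$, so Moser's composition estimate gives $f(x,y,\p_xy)\in L^\infty_xH_t^{\sigma-1/2}$ on each $[\tau,t_2]$. Apply \eqref{four}, with $\sigma+1/4$ in place of $\sigma$, to $w=\chi y$ and $g=\chi f+\chi'y$, where $\chi(t)$ is a smooth cutoff vanishing near $t_1$. This gives $P(\sigma+1/4)$. Hence $P(k)$ holds, and then $\p_x^2y=\p_ty-f\in C_xH_t^{k-1}$.

Under \eqref{H}, for $N$ small, Moser's estimate is linear in the Sobolev norm of $(y,\p_xy)$. Each of the finitely many steps then gives a bound $CN$.
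\end{proof}

\begin{thebibliography}{99}
\bibitem{Ang} S. Angenent, Nonlinear analytic semiflows, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990), 91--107.
\bibitem{CT} O. Costin, S. Tanveer, Nonlinear evolution PDEs in $\R^+\times\C^d$: existence and uniqueness of solutions, asymptotic and Borel summability properties, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 24 (2007), 795--823.
\bibitem{DE} J. Dard\'e, S. Ervedoza, On the reachable set for the one-dimensional heat equation, \emph{SIAM J. Control Optim.} 56 (2018), 1692--1715.
\bibitem{DFGZ} A. Doubova, E. Fern\'andez-Cara, M. Gonz\'alez-Burgos, E. Zuazua, On the controllability of parabolic systems with a nonlinear term involving the state and the gradient, \emph{SIAM J. Control Optim.} 41 (2002), 798--819.
\bibitem{ELT} S. Ervedoza, K. Le Balc'h, M. Tucsnak, Reachability results for perturbed heat equations, \emph{J. Funct. Anal.} 283 (2022), 109666.
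\bibitem{ETS} S. Ervedoza, A. Tendani-Soler, On the reachable space for parabolic equations, arXiv:2507.15407.
\bibitem{FI} A. V. Fursikov, O. Yu. Imanuvilov, \emph{Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.
\bibitem{HKT} A. Hartmann, K. Kellay, M. Tucsnak, From the reachable space of the heat equation to Hilbert spaces of holomorphic functions, \emph{J. Eur. Math. Soc.} 22 (2020), 3417--3440.
\bibitem{HO} A. Hartmann, M.-A. Orsoni, Separation of singularities for the Bergman space and application to control theory, \emph{J. Math. Pures Appl.} 150 (2021), 181--201.
\bibitem{KNT} K. Kellay, T. Normand, M. Tucsnak, Sharp reachability results for the heat equation in one space dimension, \emph{Anal. PDE} 15 (2022), 891--920.
\bibitem{LRR} C. Laurent, I. Rivas, L. Rosier, Exact controllability of anisotropic 1D partial differential equations in spaces of analytic functions, arXiv:2502.03800.
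\bibitem{LR} C. Laurent, L. Rosier, Exact controllability of semilinear heat equations in spaces of analytic functions, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020), 1047--1073. Preprint version (2018): Exact controllability of nonlinear heat equations in spaces of analytic functions.
\bibitem{LMS} D. A. Lutz, M. Miyake, R. Sch\"afke, On the Borel summability of divergent solutions of the heat equation, \emph{Nagoya Math. J.} 154 (1999), 1--29.
\bibitem{Mar} V. A. Marchenko, \emph{Sturm--Liouville Operators and Applications}, Birkh\"auser, 1986.
\bibitem{MRR} P. Martin, L. Rosier, P. Rouchon, On the reachable states for the boundary control of the heat equation, \emph{Appl. Math. Res. Express} (2016), 181--216.
\bibitem{Or} M.-A. Orsoni, Reachable states and holomorphic function spaces for the 1-D heat equation, \emph{J. Funct. Anal.} 280 (2021), 108852.
\bibitem{SW} A. Strohmaier, A. Waters, Analytic properties of heat equation solutions and reachable sets, \emph{Math. Z.} 302 (2022), 259--274.
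\bibitem{VK} R. Vazquez, M. Krstic, Control of 1-D parabolic PDEs with Volterra nonlinearities, Parts I and II, \emph{Automatica} 44 (2008), 2778--2803.
\end{thebibliography}
\end{document}
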